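\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{inner}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinner{#1}\inner}{\endinner}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bs}{\mathbf s}
\newcommand{\bT}{\mathbf T}
\newcommand{\sh}{\mathsf h}
\newcommand{\sn}{\mathsf n}
\newcommand{\sw}{\mathsf w}
\newcommand{\sq}{\mathsf q}
\newcommand{\ov}{\overline}
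\newcommand{\abs}{|\cdot|}
\newcommand{\rs}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{A product formula for axiomatic multiple Dirichlet series,\\ with applications to quantum algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sawin and Whitehead proved that the axiomatic multiple Dirichlet series of many arithmetic root systems are rational functions, determined by their functional equations. We evaluate these series for every arithmetic root system, allowing a twist by characters modulo $T$. With the prime $T$ removed, the series is an ordered product over the positive roots of explicit rank one factors. The complete series is obtained from this product by separating weights, as Kazhdan--Lusztig polynomials are obtained from $R$-polynomials. As an application, we determine the Betti numbers and graded characters of all simple modules over Drinfeld doubles of finite-dimensional Nichols algebras of diagonal type.
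\end{abstract}

\section{Introduction}

\subsection{Background}

Sawin \cite{Sa} attached a multiple Dirichlet series over $\F_q(T)$ to any multiplicative character and symmetric integer matrix. Sawin and Whitehead \cite{SW} found that these series are governed by Heckenberger's Weyl groupoids. They proved functional equations for two kinds of reflections, called Kubota and Dirichlet type; the second kind was also treated by Hase-Liu \cite{HL}. When $q\equiv1\bmod4$, the root system is finite, and every reflection is of one of these two kinds, they deduced that the series is rational and is determined by its functional equations \cite[Theorems 5.5 and 5.6]{SW}. Their argument does not give a formula for the series. It also does not cover twisted series, which are the subject of their fourth open problem.

For ordinary root systems there are several formulas: the averaging formula of Chinta and Gunnells \cite{CG}, used over $\F_q(T)$ by Friedlander \cite{Fr}, and the crystal formulas of \cite{BBF,Mc}. These depend on a Weyl group or a metaplectic group, which a general arithmetic root system does not have. In this paper we give a formula for all arithmetic root systems, all odd $q$, and all twists by characters modulo $T$.

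\subsection{Twisted Axiomatic Series}\label{ss:axioms}

Let $q$ be an odd prime power, $\chi$ a character of $\F_q^\times$ of even order $n$, and $\psi$ a nontrivial character of $\F_q$. Put $\varepsilon=\chi(-1)$. For $b\in\Z/n$ let $g(b)=\sum_{u\ne0}\chi(u)^b\psi(u)$, so that $g(0)=-1$. Let $G(b)=g(b)/\sqrt q$ for $b\neq0$, and $G(0)=-1$. For $h$ monic, $\rs fh$ is $\chi$ of the product of the values of $f$ at the roots of $h$.

A complex number of absolute value $q^{j/2}$, with $j\in\Z$, has \emph{weight} $j$. Let $\cR$ be the integral group ring of the multiplicative group of such numbers. An element $\sum c_i[z_i]$ has the \emph{value} $\sum c_iz_i^e$ over $\F_{q^e}$, and is determined by these values. Over $\F_{q^e}$ we compose $\chi$ with the norm and $\psi$ with the trace. By the Hasse--Davenport relation, $g(b)$ is then the value of the unit $-[-g(b)]$ of $\cR$. A bar always denotes the involution of $\cR$ which sends $[z]$ to $[q^{-j}z]$ for $z$ of weight $j$. It negates weights. Thus $\ov q=q^{-1}$, and $\ov{g(b)}=g(b)/q$ for $b\ne0$.

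Let $M$ be a symmetric $r\times r$ matrix over $\Z/n$. For a tuple $f=(f_1,\dots,f_r)$ of monic polynomials, Sawin defines $a(f)$ as the trace function of the intermediate extension of the Kummer sheaf of $\prod_i\operatorname{Res}(f_i',f_i)^{M_{ii}}\prod_{i<j}\operatorname{Res}(f_i,f_j)^{M_{ij}}$. Write $\pi^d=(\pi^{d_1},\dots,\pi^{d_r})$ and $|d|=\sum d_i$. By \cite[Theorem 1.1]{Sa}, the following axioms hold.
\begin{enumerate}
\item If $\prod f_i$ and $\prod h_i$ are coprime, then $a(fh)=a(f)a(h)\prod_{i\le j}\rs{f_i}{h_j}^{M_{ij}}\rs{h_i}{f_j}^{M_{ij}}$.
\item If $|\deg f|\le1$, then $a(f)=1$.
\item The coefficient $a(T^d)$ is the value of an element of $\cR$. For $\pi$ prime, $a(\pi^d)$ is the value of this element over $\F_{q^{\deg\pi}}$, times $\rs{\pi'}\pi^{\sum d_iM_{ii}}$.
\item We have $\sum_{\deg f=d}a(f)=q^{|d|}\,\ov{a(T^d)}$.
\item If $|d|\ge2$, then all weights in $a(T^d)$ are at most $|d|-2$.
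\end{enumerate}
We also use some immediate consequences of the definition. The coefficients are invariant under $T\mapsto T+c$. An index $i$ may be deleted if $f_i=1$ or if the $i$th row of $M$ vanishes. The entry $M_{ii}$ is irrelevant when $\deg f_i\le1$. Exchanging adjacent indices $i,j$ multiplies $a(f)$ by $\varepsilon^{M_{ij}\deg f_i\deg f_j}$.

We rescale the coefficients by a factor depending only on $d=\deg f$:
\[
H(f)=a(f)\prod_i\varepsilon^{\frac n2\binom{d_i}2}\bigl(q^{-1/2}G(M_{ii}+\tfrac n2)\bigr)^{d_i}.
\]
Let $\Lambda=\Z^r$, with standard basis $E_0=(e_1,\dots,e_r)$. A \emph{twist} is a homomorphism $\eta\colon\Lambda\to\Z/n$. Enlarge $M$ by setting $M_{i,r+1}=\eta(e_i)$ and $M_{r+1,r+1}=0$, and define
\[
Z_\eta=\sum_f\frac{H(f,T)}{H(1,\dots,1,T)}\,x^{\deg f},\qquad
Z^\circ_\eta=\sum_{T\nmid f_1\cdots f_r}H(f)\prod_i\chi(f_i(0))^{\eta(e_i)}\,x^{\deg f}.
\]
Up to the rescaling, $Z_0$ is the series $Z(\vec x;q,\chi,M)$ of \cite{SW}. By Axiom 1, $Z^\circ_\eta$ is the part of $Z_\eta$ prime to $T$. Since we may take $n=q-1$, all characters modulo $T$ are allowed.

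\subsection{Outline and Main Results}\label{ss:results}

Define a bilinear form $B\colon\Lambda\times\Lambda\to\Z/n$ by $B(e_i,e_i)=M_{ii}+n/2$, and by $B(e_i,e_j)=M_{ij}$, $B(e_j,e_i)=0$ for $i<j$. Put
\[
Q(\lambda)=B(\lambda,\lambda),\qquad(\lambda,\mu)=B(\lambda,\mu)+B(\mu,\lambda),\qquad x^\lambda\cdot x^\mu=\varepsilon^{B(\lambda,\mu)}x^{\lambda+\mu}.
\]
Fix $\eta$ and let $\eta_\lambda=\eta+(\lambda,\cdot)$. We collect the twisted series into one linear operator,
\[
Rx^\lambda=x^\lambda\cdot Z^\circ_{\eta_\lambda}.
\]

Suppose that $\alpha\in\Lambda$ has $b=Q(\alpha)\ne0$, and let $m=n_\alpha$ be the order of $b$. For $w\in\Z/n$, let $k_\alpha(w)$ be the integer $1\le k<m$ with $w=(1-k)b$ if there is one, and $m$ otherwise. Set
\[
\upsilon(w)=\varepsilon^{(m-1)w}\frac{g(b-w)}{g(-mw)},\qquad
\theta(w)=\begin{cases}\varepsilon^w&k_\alpha(w)<m,\\ \upsilon(w)&k_\alpha(w)=m.\end{cases}
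\]
With $w=\eta_\lambda(\alpha)$ and $k=k_\alpha(w)$, define
\begin{equation}\label{eq:RU}
R_\alpha x^\lambda=\begin{cases}x^\lambda\cdot\dfrac{1-x^{m\alpha}+(1-q^{-1})g(kb)x^{k\alpha}}{1-qx^{m\alpha}}&k<m,\\[2mm] x^\lambda&k=m,\end{cases}
\qquad U_\alpha x^\lambda=\upsilon(w)\,x^\lambda\cdot x^{(m-1)\alpha}.
\end{equation}
The denominator is expanded in nonnegative powers of $x^{m\alpha}$.

If $\alpha$ belongs to a basis $E$ of $\Lambda$, the \emph{reflection} of $E$ at $\alpha$ replaces $\alpha$ by $-\alpha$ and each other $e\in E$ by $e'=e+(k-1)\alpha$, where $k=k_\alpha((e,\alpha))$. This is the reflection $s_{i,E}$ of \cite[\S5.1]{SW}. We attach to it the character $J$ of $\Lambda$ given by
\begin{equation}\label{eq:J}
J(\alpha)=1,\qquad J(e)=\varepsilon^{(k-1)B(e,\alpha)}\,\theta((e,\alpha))\,\frac{G(Q(e))}{G(Q(e'))},
\end{equation}
and we also write $J$ for the operator $x^\lambda\mapsto J(\lambda)x^\lambda$. The matrix $M$ \emph{corresponds to an arithmetic root system} if only finitely many bases can be reached from $E_0$ by reflections, and $Q$ is nonzero on all their elements. Those elements are the roots.

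Consider bases $E_0,E_1,\dots,E_l$, where $E_j$ is the reflection of $E_{j-1}$ at $\beta_j$, with character $J_j$. We call the sequence \emph{reduced} if $\beta_j\in\N E_0$ and $-\beta_i\in\N E_j$ for all $i\le j$. Define
\[
\Omega_0=1,\qquad\Omega_j=J_j^{-1}U_{\beta_j}\Omega_{j-1},\qquad S_j=\Omega_{j-1}^{-1}R_{\beta_j}\Omega_{j-1}.
\]
Each $\Omega_j$ sends a monomial to an explicit multiple of a monomial. Our main result is the following.

\begin{introthm}{\ref{thm:product}}
Suppose that $M$ corresponds to an arithmetic root system with $N$ positive roots. There is a reduced sequence $E_0,\dots,E_N=-E_0$, and $\beta_1,\dots,\beta_N$ are the positive roots. For any such sequence and any twist $\eta$,
\[
R=S_N\cdots S_2S_1,\qquad\text{and in particular}\qquad Z^\circ_\eta=S_N\cdots S_2S_1(1).
\]
\end{introthm}

Thus the coefficient of $x^\mu$ in $Z_\eta^\circ$ is a sum over the partitions $\mu=\sum d_j\beta_j$. Each term is zero, or an explicit monomial in Gauss sums and $q$ times a power of $1-q^{-1}$. To restore the prime $T$, let $\Pi_+$ and $\Pi_-$ be the projections of $\cR$ onto positive and negative weights, applied to each coefficient of a series.

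\begin{introthm}{\ref{thm:full}}
Under the same hypothesis, and with $R=S_N\cdots S_1$,
\[
Z_\eta=1+\sum_{j\ge0}(-1)^j\,\Pi_+(R-1)\bigl(\Pi_-(R-1)\bigr)^j(1).
\]
This is a rational function, whose denominator divides
\[
\prod_{j=1}^N\Bigl(1-(J_1\cdots J_{j-1})(\beta_j)^n\,q^{n/n_{\beta_j}}x^{n\beta_j}\Bigr).
\]
\end{introthm}

Section \ref{s:local} describes the coefficients locally. Section \ref{s:single} proves a single variable functional equation, together with a criterion for the absence of poles. In Section \ref{s:multi} we apply the induction of \cite[Theorem 3.9]{SW} to an arbitrary reflection. The criterion then turns the functional equation for $R$ into an identity of formal power series, Theorem \ref{thm:mutation}. This is the step that leads to a formula. Section \ref{s:groupoid} iterates the identity. The iteration resembles the use of mutations to prove quantum dilogarithm identities \cite{Ke}, and it gives a partial factorization for every matrix $M$.

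\subsection{Relations with Quantum Algebra}

For the root systems they treat, Sawin and Whitehead determine the Betti numbers of the trivial module over the Nichols algebra \cite[Theorem 6.11]{SW}. They suggest that a theory of twisted series might reach other simple modules. Theorem \ref{thm:nichols} does this for every finite-dimensional Nichols algebra of diagonal type and every simple module over its Drinfeld double. In particular it determines the characters of these modules.

For small quantum groups, the characters are the subject of Lusztig's character formula. Buciumas and Patnaik \cite{BP} connected that theory with twisted Weyl group multiple Dirichlet series. For general diagonal type, the closest earlier results we know are the Shapovalov determinant of Heckenberger and Yamane \cite{HY}, the linkage principle of Vay \cite{Va}, and the calculation for type $\mathtt{ufo}(7)$ in \cite{AAMR}. Our product plays the role of Dyer's formula for $R$-polynomials \cite{Dy}. The passage from Theorem \ref{thm:product} to the formula in Theorem \ref{thm:full} is the recursion of Kazhdan and Lusztig \cite{KL}.

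\subsection{Further Questions}

\begin{enumerate}
\item \emph{Determine the remaining factor for other matrices.} When $M$ does not correspond to an arithmetic root system, Theorem \ref{thm:factor} leaves a factor $Y$ which we do not compute.
\item \emph{Remove the projections when $\eta=0$.} Our formula for $Z_\eta^\circ$ is a product, but our formula for $Z_\eta$ is not. We do not know a uniform averaging formula for $Z_0$ like that of \cite{CG}.
\end{enumerate}

\section{Local Coefficients}\label{s:local}

\subsection{Operators Attached to One Root}

Keep the notation of \eqref{eq:RU}, and let $X$ be right multiplication by $x^{m\alpha}$. Define $A_\alpha x^\lambda=x^\lambda$ if $k=m$, and
\[
A_\alpha x^\lambda=x^\lambda\cdot\frac{1+q^{-1}g(kb)x^{k\alpha}}{1-q^{-1}x^{m\alpha}}\quad\text{if }k<m.
\]
Also put $\Theta_\alpha x^\lambda=\theta(w)\,x^\lambda\cdot x^{(k-1)\alpha}$ and $F_\alpha=U_\alpha R_\alpha$.

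A \emph{string} is a coset of $\Z\alpha$ in $\Lambda$. The operators attached to $\pm\alpha$ preserve strings and commute with $X$. On one string they are $m\times m$ matrices over $\C(X)$, and identities involving both $\alpha$ and $-\alpha$ are meant in this sense. A series is \emph{$\alpha$-finite} if its part on each string is a finite linear combination of the $A_\alpha x^\lambda$.

\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item[(a)] If $k<m$, then $A_\alpha^{-1}x^\lambda=x^\lambda\cdot(1-q^{-1}g(kb)x^{k\alpha})$.
\item[(b)] We have $R_\alpha A_\alpha=\ov A_\alpha$.
\item[(c)] The operator $\Theta_\alpha$ permutes the monomials up to scalars of weight $0$, and $F_\alpha A_\alpha=A_{-\alpha}\Theta_\alpha$.
\item[(d)] We have $\ov F_\alpha=R_{-\alpha}U_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $k<m$. Replacing $\lambda$ by $\lambda+k\alpha$ replaces $w$ by $(1+k)b$, and hence $k$ by $m-k$. Since $g(kb)g(-kb)=\varepsilon^{kb}q$, we have
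\[
g(kb)g(-kb)\,x^{k\alpha}\cdot x^{(m-k)\alpha}=qx^{m\alpha}.
\]
Apply $A_\alpha$ and $\ov A_\alpha$ to the right side of (a). By this identity the results are $x^\lambda$ and $R_\alpha x^\lambda$. This proves (a) and (b), since (b) is trivial for $k=m$.

If $mw\ne0$, then $\Theta_\alpha$ shifts the whole string by $(m-1)\alpha$. Otherwise it sends $\lambda+d\alpha$ to $\lambda+e\alpha$, where $w+b(d+e)=0$ and $0\le e-d<m$. This is a bijection. For $k<m$, part (b) gives
\begin{align*}
F_\alpha A_\alpha x^\lambda=U_\alpha\ov A_\alpha x^\lambda
&=-\varepsilon^wx^\lambda\cdot\frac{g(kb)x^{(m-1)\alpha}+qx^{(m+k-1)\alpha}}{1-qx^{m\alpha}}\\
&=\varepsilon^wx^\lambda\cdot\frac{x^{(k-1)\alpha}+q^{-1}g(kb)x^{-\alpha}}{1-q^{-1}x^{-m\alpha}}.
\end{align*}
The integer attached to $-\alpha$ at $\lambda+(k-1)\alpha$ is again $k$, so this is $A_{-\alpha}\Theta_\alpha x^\lambda$. For $k=m$ both sides of (c) send $x^\lambda$ to $U_\alpha x^\lambda$. Finally,
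\[
\ov F_\alpha\ov A_\alpha=\ov A_{-\alpha}\Theta_\alpha=R_{-\alpha}A_{-\alpha}\Theta_\alpha=R_{-\alpha}U_\alpha\ov A_\alpha,
\]
which is (d).
\end{proof}

\subsection{Coefficients as Products of Local Functions}

Let $K=\F_q(T)$. At a place $v$, let $\chi_v$ be $\chi$ composed with the norm from the residue field, and let $\psi_v(z)=\psi(\operatorname{Tr}\operatorname{res}_vz\,dT)$. We use the tame symbol
\[
(y,z)_v=\chi_v\bigl((-1)^{v(y)v(z)}z^{v(y)}y^{-v(z)}\bigr).
\]
A rational function is \emph{monic} if it is a quotient of monic polynomials. For monic $f,h$, the reciprocity law gives
\begin{equation}\label{eq:rec}
\prod_\pi(f,h)_\pi=\varepsilon^{\deg f\deg h},
\end{equation}
where $\pi$ runs over the finite primes. A subscript $\pi$ on an object means that it is formed over the residue field, using $\chi_\pi$ and the additive character $u\mapsto\psi_\pi(u/\pi)$. The Hasse--Davenport relation gives, for all $c\in\Z/n$,
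\begin{equation}\label{eq:HD}
G_\pi(c)=(-1)^{\deg\pi-1}\rs{\pi'}\pi^cG(c)^{\deg\pi}.
\end{equation}

Let $\bT=\Lambda\otimes\mathbb G_m$, and write $\lambda(y)=\lambda\otimes y$. Let $\sigma_\pi$ be the bimultiplicative function on $\bT(K_\pi)$ with $\sigma_\pi(\lambda(y),\mu(z))=(y,z)_\pi^{B(\lambda,\mu)}$. It defines a central extension by $\mu_n(\C)$, with a section $\bs$ such that $\bs(\tau)\bs(\tau')=\sigma_\pi(\tau,\tau')\bs(\tau\tau')$. A \emph{local function} is a function $\Phi_\pi$ on this extension which is left invariant under $\bs(\bT(\cO_\pi))$ and satisfies $\Phi_\pi(\zeta\tau)=\zeta\Phi_\pi(\tau)$ for $\zeta\in\mu_n$. We identify it with the series $\sum_\lambda\Phi_\pi(\bs(\lambda(\pi)))x^\lambda$. For a family $\Phi=(\Phi_\pi)$ put
\[
[\Phi]=\sum_{f\in\bT(K)\text{ monic}}\ \prod_\pi\Phi_\pi(\bs(f))\,x^{\deg f}.
\]
For the families used below, each coefficient is a finite sum.

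Now let $E=(e_1,\dots,e_r)$ be any basis. Put $b_{ii}=Q(e_i)$, and $b_{ij}=(e_i,e_j)$ for $i\ne j$. Let $H^E$ denote the coefficients for the matrix with entries $b_{ii}+n/2$ and $b_{ij}$. Set
\[
x_E^d=x^{d_re_r}\cdots x^{d_1e_1},\qquad\Phi^E=\sum_dH^E(T^d)\,x_E^d.
\]
For the standard basis, $x_E^d=x^d$. By the rule for exchanging indices, $\Phi^E$ is independent of the ordering of $E$. We define $R^E$ in the same way as $R$, using $H^E$, $x_E^d$ and the basis $E$.

\begin{lemma}\label{lem:dict}
If $f=\prod e_i(f_i)$ with $f_i$ monic polynomials of degrees $d_i$, then
\[
\prod_\pi\Phi^E_\pi(\bs(f))\,x^{\deg f}=H^E(f_1,\dots,f_r)\,x_E^d.
\]
Consequently $[(\Phi^E_\pi)]=\ov{\Phi^E}$.
\end{lemma}

\begin{proof}Put $\bs_E(\tau)=\bs(e_r(\tau_r))\cdots\bs(e_1(\tau_1))$. By \eqref{eq:rec}, we must show that $\prod_\pi\Phi^E_\pi(\bs_E(f))=H^E(f)$. The cocycle of $\bs_E$ is $\prod_{i\le j}(\tau_i,\tau'_j)^{b_{ij}}$. For units $u_i$ this gives
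\[
\Phi^E_\pi(\bs_E(u\pi^d))=H^E_\pi(T^d)\prod_{i\le j}\chi_\pi(u_i)^{b_{ij}d_j}.
\]
So the product satisfies Axiom 1 with exponents $b_{ij}$. The function $H^E$ does too, by quadratic reciprocity. It remains to check that $H^E_\pi(T^d)=H^E(\pi^d)$. With $e=\deg\pi$, this follows from Axiom 3, equation \eqref{eq:HD}, Pellet's formula $\rs{\pi'}\pi^{n/2}=(-1)^{e-1}\varepsilon^{\frac n2\binom e2}$, and the congruence $\binom{ed_i}2\equiv e\binom{d_i}2+d_i\binom e2\bmod2$. The last assertion is Axiom 4.
\end{proof}

\subsection{Twisting}\label{ss:twist}

Enlarging $M$ as in \S\ref{ss:axioms} adjoins to $\Lambda$ a vector $e_{r+1}$ with $B(\lambda,e_{r+1})=\eta(\lambda)$ and $B(e_{r+1},\lambda)=0$. Identify $x^\lambda$ with $x^{e_{r+1}+\lambda}$. Then each operator with twist $\eta$ is the restriction of the untwisted operator to the coset $e_{r+1}+\Lambda$. The part of $\Phi^{E_0}$ for the enlarged matrix which lies on this coset is a multiple of
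\[
\Phi_\eta=\sum_d\frac{H(T^d,T)}{H(1,\dots,1,T)}\,x^d.
\]

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[(a)] We have $R^Ex^\lambda=[\Phi]$, where $\Phi_T=x^\lambda$ and $\Phi_\pi=\Phi^E_\pi$ for $\pi\ne T$. For a twisted operator, the sum is restricted to $f_{r+1}=T$.
\item[(b)] We have $R\Phi_\eta=Z_\eta=\ov\Phi_\eta$, and all weights in $\Phi_\eta-1$ are negative.
\item[(c)] If $\Lambda=\Z\alpha$ with basis $\alpha$ and $Q(\alpha)\ne0$, then $\Phi_\eta=A_\alpha(1)$ and $R=R_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms of $[\Phi]$ come from the elements $\lambda(T)f$ with $f$ a unit at $T$. By left invariance, such a term is the corresponding term of Lemma \ref{lem:dict}, shifted by $\lambda$ and multiplied by
\[
\sigma_T(f,\lambda(T))^{-1}\prod_{\pi\ne T}\sigma_\pi(\lambda(T),f)^{-1}=\varepsilon^{B(\lambda,\deg f)}\prod_i\chi(f_i(0))^{(\lambda,e_i)}.
\]
Here we used \eqref{eq:rec}. This proves (a), and with Lemma \ref{lem:dict} it gives $R\Phi_\eta=Z_\eta$.

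Apply Axiom 4 in degree $(d,1)$. The $q$ choices of the linear polynomial $f_{r+1}$ contribute equally, and $\ov{H(1,\dots,1,T)}=qH(1,\dots,1,T)$. Hence $Z_\eta=\ov\Phi_\eta$. The claim on weights is Axiom 5.

For (c) we quote \cite[Proposition 2.9]{SW} at a linear prime. Let $k=k_\alpha(\eta(\alpha))$. If $k=m$, then $a(T^d,T)=0$ for $d>0$. If $k<m$, then
\[
a(T^d,T)=\varepsilon^{\frac n2\binom d2}\Bigl(\frac q{g(b)}\Bigr)^d\times\begin{cases}q^{-j}&d=jm,\\ q^{-j-1}g(kb)&d=jm+k,\\0&\text{otherwise.}\end{cases}
\]
The two indices are in the opposite order there, but the resulting sign $\varepsilon^{d\eta(\alpha)}$ is $1$ whenever the coefficient is nonzero. So $\Phi_\eta=A_\alpha(1)$. Applying (b) to all the twists $\eta_\lambda$ gives $RA_\alpha=\ov A_\alpha$, and hence $R=R_\alpha$.
\end{proof}

\section{Single Variable Functional Equation}\label{s:single}

Fix $\alpha$, $b\ne0$ and $m$ as before, and write $\langle y,z\rangle_v=(y,z)_v^b$. The source of the functional equation is Kubota's Eisenstein series, in the adelic form of \cite{KP}. The local calculation is a version of the description of local coefficient matrices by Tate integrals in \cite{Sz,GSS}.

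\subsection{The Local Operator}

For a quasi-character $\varpi$ of $K_v^\times$, let $\cV_v(\varpi)$ be the space of functions on $K_v^\times$ with $W(yz^m)=\varpi(z)^{-1}W(y)$. Define $\re\varpi$ by $|\varpi|=\abs^{\re\varpi}$. Using the self-dual measure $dz$, put
\[
\kappa_vW(y)=\int\langle z,y\rangle W(y/z)\psi_v(-z)\frac{dz}{|z|},\qquad
\gamma_v(\varpi)^{-1}=\int\varpi(z)\psi_v(-z)\frac{dz}{|z|},\qquad\cF_v=\gamma_v(\varpi)\kappa_v.
\]
The integrals are limits over large balls. They converge for $\re\varpi>0$ and continue rationally, and $\gamma_v$ is Tate's gamma factor. The operator $\cF_v$ commutes with the left translations, which send $W$ to $y\mapsto\langle z,y\rangle W(zy)$.

A function on $K_\pi^\times$ has \emph{type} $w$ if $W(u\pi^d)=\chi_\pi(u)^{w+bd}W(\pi^d)$ for all units $u$. We identify it with $\sum W(\pi^d)\delta_d$, where $\delta_d=x^{d\alpha}$. The operators of Lemma \ref{lem:ops} then act on it, formed over the residue field with $\eta(\alpha)=w$. The \emph{basic function} is $A_\alpha\delta_0$, of type $0$. If $\varpi=\chi_\pi^{-mw}$ on units, put
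\[
W^\varpi(y)=\sum_jW(y\pi^{mj})\varpi(\pi)^j\in\cV_\pi(\varpi).
\]
This has the effect of substituting $X=\varpi(\pi)$.

\begin{lemma}\label{lem:local}
We have $\cF_\pi(W^\varpi)=(F_\alpha W)^\varpi$.
\end{lemma}

\begin{proof}
We omit the subscript $\pi$. Left multiplication by $\delta_d$ is a left translation up to sign, so it suffices to take $W=\delta_0$. We have
\[
\kappa\delta_0(\pi^e)=\varepsilon^{be}\int_{\cO^\times}\chi(u)^{-w-be}\psi(-u\pi^e)\,du.
\]
This vanishes for $e<-1$. With $k=k_\alpha(w)$, we get
\[
\kappa\delta_0=\varepsilon^w\Bigl(q^{-1}g(b-w)\delta_{-1}+\frac{1-q^{-1}}{1-X}\,\delta_{k-1}\Bigr),
\]
where the second term is omitted if $mw\ne0$. Similarly, $\gamma(\varpi)$ is $(1-X)/(1-q^{-1}X^{-1})$ if $mw=0$, and $\varepsilon^{mw}qX/g(-mw)$ otherwise. For $k=m$ the product is $\upsilon(w)\delta_{m-1}$ in either case. For $k<m$ it is
\[
-\varepsilon^w\,\frac{g(kb)(1-X)\delta_{m-1}+(q-1)\delta_{m+k-1}}{1-qX}.
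\]
In each case this equals $U_\alpha R_\alpha\delta_0$.
\end{proof}

\subsection{Eisenstein Series}

Let $\varpi$ vary in a family of Hecke characters $\varpi_0\abs^s$. Let $W_v\in\cV_v(\varpi_v)$ depend rationally on $q^{-s}$, and suppose that almost all $W_v$ come from the basic function. Put
\[
D(W)=\sum_{c\in K^\times/K^{\times m}}\prod_vW_v(c).
\]

\begin{prop}\label{prop:eis}
\begin{enumerate}
\item[(a)] The sums $D(W)$ and $D(\cF W)$ converge for $\re s\gg0$ and $\re s\ll0$ respectively, and define the same rational function of $q^{-s}$.
\item[(b)] Suppose that every $W_v$ is holomorphic for $\re\varpi\ge0$, and that at least one $\cF_vW_v$ is holomorphic there. Then $D(W)$ is holomorphic for $\re\varpi\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the $m$-fold cover of $\mathrm{SL}_2(K_v)$ defined by $\langle\,,\rangle_v$. The matrices $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}y&0\\0&1/y\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ have standard lifts $\sn(a)$, $\sh(y)$, $\sw$. These satisfy $\sh(y)\sh(z)=\langle y,z\rangle\sh(yz)$, $\sw\sh(y)\sw^{-1}=\sh(1/y)$, and
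\begin{equation}\label{eq:bruhat}
\sw\sn(a)\sw^{-1}=\sn(-1/a)\sh(1/a)\sw\sn(-1/a).
\end{equation}
The cover splits over $\mathrm{SL}_2(\cO_v)$, and the adelic cover splits over $\mathrm{SL}_2(K)$, compatibly with these lifts.

Let $I_v(\varpi)$ be the space of smooth genuine functions with $\phi(\sn(a)\sh(z^m)\mathsf g)=|z|^m\varpi(z)\phi(\mathsf g)$. Let $\cM_v\phi(\mathsf g)=\int\phi(\sw\sn(a)\mathsf g)\,da$ be the intertwining operator to $I_v(\varpi^{-1})$. Define the Jacquet integrals
\[
W^+_\phi(y)=|y|\int\phi(\sh(1/y)\sw\sn(a))\psi_v(-a)\,da,\qquad
W^-_\phi(y)=|y|^{-1}\int\phi(\sh(y)\sw^{-1}\sn(a))\psi_v(-a)\,da.
\]
They stabilize over large balls, so they are holomorphic in $\varpi$. By the Bruhat decomposition, $W^+$ and $W^-$ identify the twisted Jacquet modules of $I_v(\varpi)$ and $I_v(\varpi^{-1})$ with $\cV_v(\varpi)$. Moreover, any holomorphic family in $\cV_v(\varpi)$ lifts to a holomorphic section supported on the big cell.

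By \eqref{eq:bruhat} and a change of variables,
\[
\cM_v\phi(\sh(y)\sw^{-1}\sn(a))=|y|^2\int\langle z,y\rangle\,\phi(\sh(z/y)\sw\sn(a-z))\frac{dz}{|z|^2}.
\]
For $\phi$ supported on the big cell, we may integrate this against $\psi_v(-a)$ over a large ball. The result is
\begin{equation}\label{eq:kernel}
W^-_{\cM_v\phi}=\kappa_vW^+_\phi.
\end{equation}
Both sides factor through the twisted Jacquet module, so this holds for all $\phi$.

At a finite place where $\varpi$ is unramified, let $\phi_v^\circ$ be the spherical vector with $\phi^\circ_v(1)=1$ and $\phi_v^\circ(\sh(y))=0$ for $m\nmid v(y)$. Evaluate the integrals by applying \eqref{eq:bruhat} where $|a|>1$. We find
\[
W^+_{\phi_v^\circ}=(\delta_0+q_v^{-1}g_v(b)\delta_1)^\varpi,\qquad
\cM_v\phi_v^\circ=\frac{L_v(\varpi)}{L_v(\abs\varpi)}\,\phi_v^\circ.
\]
So the basic function is the Jacquet integral of $L_v(\abs\varpi)\phi_v^\circ$.

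Let $S$ be a finite set containing $\infty$ and all places where $W_v$ is not basic. Choose $\phi_S=\bigotimes_{v\in S}\phi_v$ with $W^+_{\phi_v}=W_v$, and put
\[
\varphi(\mathsf g)=\Per(\phi_S)(\mathsf g)=\sum_{c\in K^\times/K^{\times m}}(\phi_S\otimes\phi^\circ)(\sh(c)\mathsf g).
\]
We use three facts from \cite[II.1 and IV.1]{MW}, which treats covering groups over function fields. The Eisenstein series $\mathcal E(\varphi)$ converges for $\re s\gg0$ and is rational in $q^{-s}$. It satisfies $\mathcal E(\varphi)=\mathcal E(\cM\varphi)$, where the global intertwining operators at $\varpi$ and $\varpi^{-1}$ are mutually inverse. Finally, a family of Eisenstein series is holomorphic wherever its constant term is.

By unfolding, $D(W)$ is the first Fourier coefficient of $L^S(\abs\varpi)\mathcal E(\varphi)$. The functional equation of the Hecke $L$-function gives
\[
L^S(\abs\varpi)\cM\varphi=L^S(\varpi)\Per(\cM_S\phi_S)=L^S(\abs\varpi^{-1})\Per(\gamma_S(\varpi)\cM_S\phi_S).
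\]
By \eqref{eq:kernel}, the Eisenstein series of the right side has first Fourier coefficient $D(\cF W)$. This proves (a).

For (b), choose the $\phi_v$ holomorphic. The constant term is
\begin{equation}\label{eq:constant}
L^S(\abs\varpi)\varphi+L(\varpi)\Per\Bigl(\bigotimes_{v\in S}L_v(\varpi)^{-1}\cM_v\phi_v\Bigr),
\end{equation}
where $L(\varpi)$ is the complete $L$-function. Equation \eqref{eq:bruhat} shows that the part of $\cM_v\phi(\mathsf g)$ with $|a|$ large is a geometric series. Hence $L_v(\varpi)^{-1}\cM_v$ is holomorphic, and at $\varpi_v=1$ it is a positive multiple of the operator sending $\phi$ to
\[
\mathsf g\mapsto\sum_{z\in K_v^\times/K_v^{\times m}}|z|^{-1}\phi(\sh(z)\sw^2\mathsf g).
\]
So \eqref{eq:constant} has at most simple poles, at $\varpi=\abs$ and $\varpi=1$.

Suppose first that $\varpi=\abs$, and take the place $v\in S$ at which $\cF_vW_v$ is holomorphic. Since $\gamma_v$ has a pole, $\kappa_vW_v$ vanishes at this point. By \eqref{eq:kernel} and the exactness of the twisted Jacquet functor, $W_v$ lifts at this point to an element of $\ker\cM_v$. Extend this element to a holomorphic section. Then correct it by a section which is supported on the big cell and vanishes at the point, so that its Jacquet integral is $W_v$. With this choice of $\phi_v$, \eqref{eq:constant} has no pole.

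Now suppose that $\varpi=1$. The function $\Per(\phi_S)$ is determined by its values at elements $\mathsf g$ supported on $S$, where it equals $\sum_u\phi_S(\sh(u)\mathsf g)$, summed over $u\in\cO_S^\times/\cO_S^{\times m}$. This group has order $m^{|S|}$. It embeds in $K_S^\times/K_S^{\times m}$, which has order $m^{2|S|}$, and it is isotropic by reciprocity. So it is its own annihilator. Since $\langle u,u\rangle_S=1$, the substitution $z\mapsto z/u$ gives
\[
\sum_u\sum_z|z|^{-1}\phi_S(\sh(z)\sh(u)\sw^2\mathsf g)
=\sum_z|z|^{-1}\phi_S(\sh(z)\sw^2\mathsf g)\sum_u\langle z,u\rangle_S=m^{|S|}\varphi(\mathsf g).
\]
The ratio $L(\varpi)/L^S(\abs\varpi)$ has a negative limit at $\varpi=1$. Therefore $\cM$ acts on these functions $\varphi$ by a negative scalar, which is $-1$ because $\cM^2=1$. The expression \eqref{eq:constant} equals $L^S(\abs\varpi)(\varphi+\cM\varphi)$, so it again has no pole.
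\end{proof}

\subsection{The Functional Equation}

Let $W=(W_\pi)$ be a family of $\alpha$-finite functions of types $w_\pi$, almost all basic. Regard
\[
[W]=\sum_{c\text{ monic}}\prod_\pi W_\pi(c)\,\delta_{\deg c}
\]
as a series with twist $w=\sum w_\pi\deg\pi$. Let $FW$ be the family $(F_\alpha W_\pi)$, expanded in the direction $-\alpha$.

\begin{theorem}\label{thm:single}
\begin{enumerate}
\item[(a)] The series $\ov A_\alpha^{-1}[W]$ is a finite sum, and $\ov A_{-\alpha}^{-1}[FW]=\Theta_\alpha\ov A_\alpha^{-1}[W]$. In particular $[FW]=\ov F_\alpha[W]$.
\item[(b)] If $F_\alpha W_T$ is a finite sum of monomials, then so is $[W]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $[W]=\sum_{j=0}^{m-1}[W]_j(X)\delta_j$. For $X\in\C^\times$, let $\varpi$ be the Hecke character which equals $\chi_\pi^{-mw_\pi}$ on $\cO_\pi^\times$ and has $\varpi_\infty(z)=\chi(\operatorname{lc}z)^{mw}X^{-\deg z}$. Here $\operatorname{lc}$ is the leading coefficient. The condition $\re\varpi\ge0$ means $|X|\le1$. Define $W^j_\infty\in\cV_\infty(\varpi)$ to be
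\[
W^j_\infty(c)=\chi(\operatorname{lc}c)^{-w-bj}X^{(\deg c-j)/m}
\]
if $\deg c\equiv j\bmod m$, and zero otherwise. Expanding the definitions gives
\[
D\Bigl(W^j_\infty\otimes\bigotimes_\pi W_\pi^\varpi\Bigr)=m\,[W]_j(X).
\]
The functions $W_\infty^j$ span an eigenspace for left translation by $\cO_\infty^\times$, and $\cF_\infty$ preserves this space. By Lemma \ref{lem:local} and Proposition \ref{prop:eis}(a), we have $[W]=\mathcal G[FW]$. Here $\mathcal G$ is the matrix of $\cF_\infty$, which depends only on $w$.

To find $\mathcal G$, take $W_T=A_\alpha\delta_d$ and all other $W_\pi$ basic. Lemmas \ref{lem:ops} and \ref{lem:R}(c) give $[W]=\ov A_\alpha\delta_d$ and $[FW]=\ov A_{-\alpha}\Theta_\alpha\delta_d$. Hence
\begin{equation}\label{eq:G}
\ov A_\alpha^{-1}\mathcal G=\Theta_\alpha^{-1}\ov A_{-\alpha}^{-1}.
\end{equation}
This proves the identity in (a) for rational functions.

Each coordinate of $\ov A_\alpha^{-1}[W]$ is a sum $D$ whose function at infinity is given by a row of $\ov A_\alpha^{-1}$. By Lemma \ref{lem:ops}(a) and \eqref{eq:G}, this function and its image under $\cF_\infty$ are both Laurent polynomials in $X$. The functions $W_\pi^\varpi$ have poles only where $\re\varpi=-1$. So Proposition \ref{prop:eis}(b) shows that $\ov A_\alpha^{-1}[W]$ has no pole with $0<|X|\le1$. Applied to the $\alpha$-finite functions $y\mapsto F_\alpha W_\pi(1/y)$, the same statement shows that $\ov A_{-\alpha}^{-1}[FW]$ has no pole with $1\le|X|<\infty$. The two differ by the monomial matrix $\Theta_\alpha$, so both are Laurent polynomials. This proves (a).

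By (a), the only possible pole of $[W]$ in $\C^\times$ is $X=q^{-1}$. Under the hypothesis of (b), Proposition \ref{prop:eis}(b) excludes this pole, using the place $T$.
\end{proof}

\section{Multivariable Functional Equation}\label{s:multi}

Let $E$ be a basis, let $\alpha\in E$ have $Q(\alpha)\ne0$, and let $E'$ and $J$ be the reflected basis and the character \eqref{eq:J}. We order $E$ so that $\alpha=e_1$.

The sum $[\Phi]$ breaks up according to the coordinates $f'=(f_2,\dots,f_r)$. By \eqref{eq:rec}, the contribution of one $f'$ is
\begin{equation}\label{eq:coset}
x^{\deg f'}\cdot[W],\qquad W_\pi(y)=\Phi_\pi\bigl(\bs(f')\bs(\alpha(y))\bigr).
\end{equation}
By left invariance, $W_\pi$ has type $(v_\pi(f'),\alpha)$. It is the part of $\Phi_\pi$ on the string through $v_\pi(f')$, up to a constant depending only on $f'$. The types add up to $(\deg f',\alpha)$. Thus Theorem \ref{thm:single} applies to each contribution \eqref{eq:coset} for which all the $W_\pi$ are $\alpha$-finite.

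We also need the identity
\begin{equation}\label{eq:Jpi}
J_\pi=J^{\deg\pi}.
\end{equation}
To prove it, let $w=(e,\alpha)$ for $e\in E\setminus\{\alpha\}$. If $mw=0$, then $Q(e')=Q(e)$ and $J(e)$ is a power of $\varepsilon$. Otherwise $J(e)$ is a power of $\varepsilon$ times $G(b-w)G(Q(e))/G(-mw)G(Q(e'))$. Since $Q(e')=Q(e)+(m-1)w+b$, the extra factors in \eqref{eq:HD} cancel.

\begin{theorem}\label{thm:localFE}
The series $\Phi^E$ is $\alpha$-finite, and $F_\alpha\Phi^E=J\Phi^{E'}$.
\end{theorem}

\begin{proof}
Strings are indexed by $d'=(d_2,\dots,d_r)$. We use induction on $|d'|$, for all $q$, $\chi$ and $\psi$ at once.

For $d'=0$, Lemma \ref{lem:R}(c) shows that the two series are $A_\alpha(1)$ and $A_{-\alpha}(1)$. On the string through $e\in E\setminus\{\alpha\}$, it shows that $\Phi^E$ is $q^{-1/2}G(Q(e))A_\alpha x^e$ and $\Phi^{E'}$ is $q^{-1/2}G(Q(e'))A_{-\alpha}x^{e'}$. Both cases follow from Lemma \ref{lem:ops}(c) and the definition of $J$.

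Let $|d'|\ge2$. On the string $d'$, write $\Phi^E=A_\alpha p$ and $J\Phi^{E'}=A_{-\alpha}p'$, where $p$ and $p'$ are Laurent series in opposite directions. By Axiom 5 and Lemma \ref{lem:ops}(a), all weights in $p$ and $p'$ are at most $-2$.

By Lemma \ref{lem:dict}, the part of $[(\Phi^E_\pi)]$ on this string is $\ov A_\alpha\ov p$. Consider the $q$ tuples $f'=\pi^{d'}$ with $\pi$ linear. Each contributes $R_\alpha A_\alpha p=\ov A_\alpha p$, by Lemma \ref{lem:R}(c) and translation invariance. The remaining tuples therefore contribute $\ov A_\alpha(\ov p-qp)$. By \eqref{eq:Jpi}, the same tuples contribute $\ov A_{-\alpha}(\ov{p'}-qp')$ to $[(J_\pi\Phi^{E'}_\pi)]$.

For each remaining tuple, $|v_\pi(f')|<|d'|$ at every prime. So the inductive hypothesis and Theorem \ref{thm:single}(a) give
\[
\ov{p'}-qp'=\Theta_\alpha(\ov p-qp).
\]
This holds over every extension of $\F_q$, and hence holds coefficientwise in $\cR$. The barred terms have weights at least $2$, the others have weights at most $0$, and $\Theta_\alpha$ preserves weights. Hence $p'=\Theta_\alpha p$. The exponents in $p$ are bounded below, those in $p'$ are bounded above, and $\Theta_\alpha$ moves exponents by a bounded amount. So $p$ is a finite sum, and Lemma \ref{lem:ops}(c) completes the induction.
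\end{proof}

The next theorem is an identity of formal series, in which $R^E$ and $R_\alpha$ are expanded in the directions of $E$, and $R^{E'}$ and $R_{-\alpha}$ in the directions of $E'$.

\begin{theorem}\label{thm:mutation}
For any twist, put $C=R^ER_\alpha^{-1}$ and $\widetilde U=J^{-1}U_\alpha$. Then $Cx^\lambda$ has finitely many terms on each string, and
\[
R^{E'}=R_{-\alpha}\,\widetilde U\,C\,\widetilde U^{-1}.
\]
\end{theorem}

\begin{proof}
As in \S\ref{ss:twist}, we treat the twist by enlarging the lattice and restricting all sums to $f_{r+1}=T$. By Lemma \ref{lem:R}(a), we have $Cx^\lambda=[\Phi]$, where
\[
\Phi_T=R_\alpha^{-1}x^\lambda=A_\alpha\ov A_\alpha^{-1}x^\lambda,\qquad\Phi_\pi=\Phi^E_\pi\quad(\pi\ne T).
\]
These functions are $\alpha$-finite, by Lemma \ref{lem:ops}(a) and Theorem \ref{thm:localFE}. Their images under $F_\alpha$ are $U_\alpha x^\lambda$ and $J_\pi\Phi^{E'}_\pi$. The first is a single term, so Theorem \ref{thm:single}(b) shows that each contribution \eqref{eq:coset} is a finite sum. Only finitely many $f'$ contribute to a given string, which proves the first assertion.

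By Theorem \ref{thm:single}(a) and \eqref{eq:Jpi}, on each string we have
\[
\ov F_\alpha Cx^\lambda=JR^{E'}J^{-1}U_\alpha x^\lambda.
\]
By Lemma \ref{lem:ops}(d), the left side is $R_{-\alpha}U_\alpha Cx^\lambda$. Since $Cx^\lambda$ is finite on each string, its expansion in the direction $-\alpha$ is obtained by expanding $R_{-\alpha}$. Finally, $J$ commutes with $R_{-\alpha}$ because $J(\alpha)=1$.
\end{proof}

\section{Groupoid Structure}\label{s:groupoid}

Say that an operator is \emph{supported on} $P\subseteq\Lambda$ if it sends each $x^\lambda$ to a series with exponents in $\lambda+P$. For a basis $E$, the operators supported on $\N E$ form a ring. Call one \emph{unipotent} if the coefficient of $x^\lambda$ in the image of $x^\lambda$ is always $1$. Unipotent operators are invertible in this ring. Each $\Omega_j$ shifts all exponents by one fixed vector, so conjugation by $\Omega_j$ preserves supports and unipotence.

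\begin{theorem}\label{thm:factor}
Let $M$ and $\eta$ be arbitrary, and let $E_0,\dots,E_l$ be a reduced sequence. Then $R=YS_l\cdots S_1$, where $Y$ is unipotent and supported on $\N E_0\cap\N E_l$.
\end{theorem}

\begin{proof}
Put $R_j=\Omega_j^{-1}R^{E_j}\Omega_j$ and $S'_j=\Omega_j^{-1}R_{-\beta_j}\Omega_j$. Theorem \ref{thm:mutation} gives operators $C_j$, finite on each $\beta_j$-string, such that
\[
R_{j-1}=C_jS_j,\qquad R_j=S'_jC_j.
\]
Solving these equations on each string shows that $C_j$ is supported on $\N E_{j-1}\cap\N E_j$.

Let $Y_j=R(S_j\cdots S_1)^{-1}$, computed in the ring for $E_0$. We claim that
\[
Y_j=(S'_j\cdots S'_1)^{-1}R_j,
\]
where the right side is computed in the ring for $E_j$. This is trivial for $j=0$. Assume it for $j-1$. Then $Y_{j-1}$ and $S_j^{-1}$ are supported on both $\N E_0$ and $\N E_{j-1}$, so their product may be computed in either ring. In the ring for $E_{j-1}$ it is
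\[
Y_j=(S'_{j-1}\cdots S'_1)^{-1}C_j.
\]
Because the sequence is reduced, all the factors here are also supported on $\N E_j$. In the ring for $E_j$ we have $C_j=(S_j')^{-1}R_j$, which proves the claim. Take $Y=Y_l$.
\end{proof}

\begin{theorem}\label{thm:product}
Suppose that $M$ corresponds to an arithmetic root system with $N$ positive roots. There is a reduced sequence $E_0,\dots,E_N=-E_0$, and $\beta_1,\dots,\beta_N$ are the positive roots. For any such sequence and any twist, $R=S_N\cdots S_1$.
\end{theorem}

\begin{proof}
By a result of Heckenberger \cite[Proposition 5.4 and its proof]{SW}, the open cones dual to the reachable bases are the chambers of the arrangement of root hyperplanes. A reflection crosses one wall. A generic line segment from the chamber of $E_0$ to its negative crosses each hyperplane exactly once. The bases along it form a sequence ending at $-E_0$, up to ordering. A root which is positive on the chamber of $E$ lies in $\N E$, so this sequence is reduced. The operator $Y$ of Theorem \ref{thm:factor} is unipotent and supported on $\N E_0\cap(-\N E_0)=\{0\}$. Hence $Y=1$.
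\end{proof}

\begin{theorem}\label{thm:full}
Under the same hypothesis, $\Phi_\eta$ is the unique power series over $\cR$ such that $\ov\Phi_\eta=S_N\cdots S_1\Phi_\eta$ and all weights in $\Phi_\eta-1$ are negative. We have
\[
Z_\eta=\ov\Phi_\eta=1+\sum_{j\ge0}(-1)^j\,\Pi_+(R-1)\bigl(\Pi_-(R-1)\bigr)^j(1).
\]
Moreover, $Z_\eta\prod_j\bigl(1-(J_1\cdots J_{j-1})(\beta_j)^nq^{n/n_{\beta_j}}x^{n\beta_j}\bigr)$ is a polynomial.
\end{theorem}

\begin{proof}
The operators $S_j$ are defined over $\cR$, and Theorem \ref{thm:product} holds over every extension of $\F_q$. So $\Phi_\eta$ has the two stated properties, by Lemma \ref{lem:R}(b). For any $\Phi$ with these properties, separating weights in $\ov\Phi-\Phi=(R-1)\Phi$ gives
\[
\Phi=1-\Pi_-(R-1)\Phi,\qquad\ov\Phi=1+\Pi_+(R-1)\Phi.
\]
The operator $R-1$ raises the total degree. Iterating the first equation therefore proves uniqueness and the formula.

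For the last assertion, perform the same reflections in the enlarged lattice of \S\ref{ss:twist}. Let $Z^{(j)}$ be the part of $\ov{\Phi^{E_j}}$, for the enlarged basis, on the coset $e_{r+1}+\Lambda$. Then $Z^{(0)}$ is a nonzero multiple of $Z_\eta$, and $Z^{(j)}$ has exponents in a translate of $\N E_j$.

Put $D_j=1-q^{n/n_{\beta_j}}x^{n\beta_j}$. Apply the bar involution to Theorem \ref{thm:localFE}. It shows that $D_jZ^{(j-1)}$ is finite on each $\beta_j$-string, and that
\[
D_jZ^{(j-1)}=P_jZ^{(j)},\qquad P_j=D_jR_{\beta_j}\ov U_{\beta_j}^{-1}J_j.
\]
Here we used $\ov R_{\beta_j}=R_{\beta_j}^{-1}$, from Lemma \ref{lem:ops}(b). The operator $P_j$ has finite support, so this is an identity of formal series. We also have $P_jx^{n\mu}=J_j(\mu)^nx^{n\mu}P_j$ for $\mu\in\Lambda$. Hence $Z^{(0)}$ times the product in the statement equals $P_1\cdots P_NZ^{(N)}$. Its exponents lie in $\N E_0$ and in a translate of $-\N E_0$, so there are finitely many.
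\end{proof}

\section{Quantum Algebra}\label{s:quantum}

\subsection{Simple Modules}

Let $V$ have basis $v_1,\dots,v_r$ and braiding $v_i\otimes v_j\mapsto\sq_{ij}v_j\otimes v_i$, where the $\sq_{ij}$ are roots of unity. Suppose that its Nichols algebra $\fB=\fB(V)$ is finite-dimensional. Adjoin a vector $v_{r+1}$, again with a diagonal braiding by roots of unity. Let
\[
\cL=\operatorname{ad}\fB\,(v_{r+1})\subset\fB(V\oplus\C v_{r+1}),
\]
graded by $\Lambda$ with $v_{r+1}$ in degree $0$. If $V$ is realized over a finite abelian group $\Gamma$, then every simple module over the Drinfeld double of $\fB\#\C\Gamma$ is, as a graded $\fB$-module, of this form. Moreover $\fB(V\oplus\C v_{r+1})\cong\fB(\cL)\#\fB$. For both facts see \cite[\S2]{AA}.

Choose a root of unity $\zeta$ of even order $n$, a matrix $M$ and a twist $\eta$ such that
\[
\sq_{ii}=\zeta^{Q(e_i)},\qquad\sq_{ij}\sq_{ji}=\zeta^{(e_i,e_j)},\qquad\sq_{i,r+1}\sq_{r+1,i}=\zeta^{\eta(e_i)}.
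\]
By \cite{He}, $M$ corresponds to an arithmetic root system. The Hilbert series of $\fB$ is $\prod_j(1-x^{m_j\beta_j})/(1-x^{\beta_j})$, where $\beta_1,\dots,\beta_N$ are as in Theorem \ref{thm:product} and $m_j=n_{\beta_j}$.

In this section monomials commute. Let $\ell\colon\Lambda\to\Z/n$ be the linear form with $\ell(e_i)=Q(e_i)$. Let $k_j(\lambda)$ be the integer $1\le k<m_j$ with
\[
\eta(\beta_j)+(\lambda,\beta_j)+kQ(\beta_j)=\ell(\beta_j)
\]
if there is one, and $m_j$ otherwise. Put $\nu_j(\lambda)=\#\{i<j:k_i(\lambda)<m_i\}$. Define operators $\mathsf S_j$ over $\Z[t^{\pm1}]$ as follows. If $k_j(\lambda)=m_j$, then $\mathsf S_jx^\lambda=x^\lambda$. Otherwise
\[
\mathsf S_jx^\lambda=\sum_{d\ge0}c_d\,t^{\nu_j(\lambda)-\nu_j(\lambda+d\beta_j)}x^{\lambda+d\beta_j},\qquad
\sum_dc_dz^d=\frac{1-z^{m_j}-(t-t^{-1})z^{k_j(\lambda)}}{1-t^2z^{m_j}}.
\]

\begin{theorem}\label{thm:nichols}
The series
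\[
P(t,x)=\sum_{i,\mu}(-t)^{-i}\dim\Tor_i^{\fB}(\C,\cL)_\mu\,x^\mu
\]
is the unique element of $1+t^{-1}\Z[t^{-1}][[x]]$ satisfying
\[
P(t^{-1},x)=\mathsf S_N\cdots\mathsf S_1P(t,x).
\]
The graded character of $\cL$ is $P(1,x)\prod_j(1-x^{m_j\beta_j})/(1-x^{\beta_j})$.
\end{theorem}

\begin{proof}
Choose $q\equiv1\bmod n$. Consider the homomorphism $\cR\to\Z[t^{\pm1}]$ which sends a number of weight $j$ to $t^j$. It sends $q$ to $t^2$, $\varepsilon$ to $1$, every $G(c)$ to $-1$, and $g(c)$ to $-t$ for $c\ne0$. It turns the bar involution into $t\mapsto t^{-1}$.

We first find the image of $\Phi_\eta$. For any matrix, $a(T^d)$ is the alternating trace of Frobenius on groups $H^j$ which are pure of weight $j$. The dimension of $H^j$ is that of the degree $d$ part of $\Tor_{|d|-j}(\C,\C)$ over the corresponding Nichols algebra. This is \cite[Corollary 6.8 and the proof of Theorem 6.9]{SW}, which rests on \cite{KS}. Hence $H(T^d)$ maps to $\sum_i(-t)^{-i}\dim\Tor_i(\C,\C)_d$.

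Apply this to $V\oplus\C v_{r+1}$. Let $\mathcal N$ be the part of its Nichols algebra of degree one in $v_{r+1}$. Then $\mathcal N\cong\cL\otimes\fB$ is free as a right $\fB$-module, and $\mathcal N\otimes_\fB\C\cong\cL$ as a left module. The part of the bar complex of degree one in $v_{r+1}$ is the two-sided bar complex of $\mathcal N$ over $\fB$, shifted by one. Its homology in degree $i+1$ is therefore $\Tor_i^\fB(\C,\cL)$. So $\Phi_\eta$ maps to $P(t,x)$.

We next find the image of $S_j$. Each character $J_j$ maps to $1$. The scalar $\upsilon(w)$ maps to $t$ if $k_\alpha(w)<m$, and to $1$ otherwise. The operator $\Omega_{j-1}$ shifts exponents by $\rho_j=\sum_{i<j}(m_i-1)\beta_i$.

For a basis $E$, let $\ell_E$ be the linear form which agrees with $Q$ on $E$. If $E'$ is the reflection of $E$ at $\alpha$, then
\[
\ell_{E'}=\ell_E+(m-1)(\alpha,\cdot).
\]
Indeed, both sides equal $b$ at $-\alpha$. At $e'=e+(k-1)\alpha$ they differ by $(k-m)(e,\alpha)+k(k-1)b$, which is zero. It follows that $(\rho_j,\beta_j)=Q(\beta_j)-\ell(\beta_j)$, so that
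\[
k_{\beta_j}\bigl(\eta_{\lambda+\rho_j}(\beta_j)\bigr)=k_j(\lambda).
\]
Thus $\Omega_{j-1}x^\lambda$ maps to $t^{\nu_j(\lambda)}x^{\lambda+\rho_j}$, and $S_j$ maps to $\mathsf S_j$.

The equation for $P$ now follows from Theorem \ref{thm:full}, and uniqueness follows by the same recursion. The character formula is the Euler characteristic of a minimal free resolution of $\cL$.
\end{proof}

\subsection{An Example}

\begin{example}
Take $n=6$ and $M=\left(\begin{smallmatrix}5&3\\3&0\end{smallmatrix}\right)$. The reflection at $e_1$ is of neither Kubota nor Dirichlet type, so the theorems of \cite{SW} on rationality and Betti numbers do not apply. The positive roots are $e_1$, $2e_1+e_2$, $e_1+e_2$, $e_2$, with $m_j=3,6,3,2$.

Let $\eta=0$, so that $\cL=\C$. In degrees at most $(3,2)$, the recursion first gives the terms
\[
1-t^{-1}(x_1+x_2)+t^{-2}(x_1^3+x_2^2).
\]
These contribute to $P(t^{-1},x)-P(t,x)$ in two further degrees.

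In degree $(1,2)$, the operator $\mathsf S_1$ contributes $-t^{-2}(t-t^{-1})$ from $x_2^2$, and $\mathsf S_3$ contributes $t^{-2}(t-t^{-1})$ from $x_2$. The second contribution includes a factor $t^{-1}$ from $\nu_3$. They cancel, so there is no homology in this degree.

In degree $(3,2)$, the operator $\mathsf S_1$ contributes $1-t^{-2}$ from $x_2^2$. The coefficient of $x_1$ is $-t$ after $\mathsf S_1$ is applied, and from it $\mathsf S_3$ contributes $t^2-1$. The sum is $t^2-t^{-2}$, so the coefficient of $x_1^3x_2^2$ in $P$ is $t^{-2}$. Thus $\fB$ has exactly one defining relation of degree $(3,2)$, and no higher syzygies in that degree.
\end{example}

\end{document}
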